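\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\def\cW{{\mathcal W}}
\def\cM{{\mathcal M}}
\def\cC{{\mathcal C}}
\def\R{{\mathbb R}}
\def\eps{\varepsilon}
\def\sM{{\mathsf M}}
\def\sA{{\mathsf A}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title{On accessibility and ergodicity without center bunching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a $C^\infty$, volume preserving, essentially accessible partially hyperbolic diffeomorphism is ergodic, unless $E^s\oplus E^u$ is annihilated by a nontrivial smooth covector field along the stable or the unstable leaf of almost every point. There is no bunching, pinching or coherence hypothesis, and the center can have any dimension. The exceptional case has infinite codimension, also among symplectomorphisms. This reduces the smooth case of the Pugh--Shub ergodicity conjecture to a rigid situation, and complements the results of Burns--Wilkinson and Saghin.
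\end{abstract}

\maketitle

\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

Throughout, $M$ is a closed connected manifold of dimension $d$ and $m$ is a smooth volume of total mass one.

\begin{definition}
A diffeomorphism $f$ of $M$ is \emph{partially hyperbolic} if there are a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$, with $E^s,E^u$ nontrivial, and a Riemannian metric such that
$$|Df\,v^s|<\min\{1,|Df\,v^c|\},\qquad \max\{1,|Df\,v^c|\}<|Df\,v^u|$$
for all unit vectors $v^*\in E^*$ based at the same point.
\end{definition}

Let $\cW^s,\cW^u$ be the stable and unstable foliations. A measurable set is \emph{bi-saturated} if it is a union of stable leaves and also a union of unstable leaves. It is \emph{bi-essentially saturated} if it agrees mod $0$ with a union of stable leaves, and agrees mod $0$ with a union of unstable leaves. The map $f$ is \emph{essentially accessible} if every bi-saturated set has measure $0$ or $1$.

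Pugh and Shub conjectured that a volume preserving, essentially accessible, partially hyperbolic $C^2$ diffeomorphism is ergodic \cite{PS00}. This is known under center bunching, which makes the holonomies between centers regular. We consider the case where there is no bunching and these holonomies are only H\"older.

\begin{definition}
A \emph{normal field} along a stable or unstable leaf $W$ is a $C^\infty$ section of $T^*M|_W$ which vanishes on $E^s\oplus E^u$ and has no zero of infinite order.
\end{definition}

On an open dense subset of $W$, the kernel of a normal field is a $C^\infty$ field of hyperplanes containing $E^s\oplus E^u$. This is a strong restriction, since in general $E^s$ is only H\"older along unstable leaves and $E^u$ is only H\"older along stable leaves.

\begin{theorem}\label{th:main}
Let $f$ be a $C^\infty$, volume preserving, essentially accessible partially hyperbolic diffeomorphism. Then at least one of the following holds:
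\begin{enumerate}
\item $f$ is ergodic, and has the Kolmogorov property;
\item for almost every $x$, one of the leaves $\cW^s(x)$, $\cW^u(x)$ carries a normal field.
\end{enumerate}
\end{theorem}

\begin{remark}
The theorem does not settle the whole conjecture. It gives no conclusion in case (2), which contains the algebraic examples, and the proof needs many more than two derivatives.
\end{remark}

Theorem \ref{th:main} follows from a statement in which accessibility plays no role. For a measurable set $A$, let
$$\hat A=\{x\in M:\ \text{there is $N$ such that } m(A\cap B(x,r))\ge r^N\text{ for all small }r\}.$$

\begin{theorem}\label{th:sat}
Let $f$ be a $C^\infty$, volume preserving partially hyperbolic diffeomorphism, and let $A$ be bi-essentially saturated. Then $\hat A$ is bi-saturated. For almost every $x$ such that $\cW^s(x)$ and $\cW^u(x)$ carry no normal field, $x\in A$ if and only if $x\in\hat A$.
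\end{theorem}

Normal fields can be removed from a whole family of maps at once.

\begin{theorem}\label{th:fam}
Let $(f_z)$ be a smooth family of volume preserving partially hyperbolic $C^\infty$ diffeomorphisms, with $z$ in a compact manifold of any dimension, possibly with boundary. There are volume preserving $h_1,h_2$, arbitrarily $C^\infty$ close to the identity, with the following property. For every $z$, all volume preserving diffeomorphisms in a $C^\infty$ neighborhood of $h_1f_zh_2$ have no normal fields and have the Kolmogorov property. If $m$ is a symplectic volume, $h_1$ and $h_2$ can be taken symplectic.
\end{theorem}

We now place these results among earlier ones. After \cite{GPS94,PS00}, Burns and Wilkinson proved the conjecture for center bunched maps \cite{BW10}; see also \cite{RRU08} for one-dimensional center. Their proof shows that the Lebesgue density points of a bi-essentially saturated set form a bi-saturated set, and Theorem \ref{th:sat} is a substitute for this fact. The differentiability of the holonomies between centers in class $C^{1+\theta}$ is due to Brown \cite{Br22} and, assuming only $\theta$-bunching, to Saghin \cite{Sa23}, who applies it to ergodicity.

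When bunching fails, ergodicity has been obtained from center exponents of one sign \cite{BDP02}, from nonuniform bunching \cite{ABW09}, after $C^1$ perturbations \cite{ACW21}, and from expansion on average in a two-dimensional center \cite{Co26}. Smooth perturbation results for bunched and pinched maps are in \cite{LZ}.

The prevalence of irregular invariant bundles was shown in \cite{HW99}. The idea of measuring non-integrability by the non-smoothness of $E^s$ along unstable leaves comes from the \emph{templates} of Tsujii \cite{Ts18} and Tsujii--Zhang \cite{TZ23}. Eskin--Potrie--Zhang \cite{EPZ23} adapted it to partially hyperbolic measures; see also \cite{LXZ26}. Those results on templates concern dimension three, where the center is automatically bunched.

\subsection{Ideas of the proofs}
Without bunching, holonomies destroy the shape of small balls, and density points need not be preserved. We study $\varphi=1_A$ near an orbit segment $x,\dots,f^nx$ instead. As in \cite{Sa23}, we iterate smooth approximations of the invariant bundles. We add center directions at both ends of the segment, long enough to absorb the approximation errors. The resulting vector fields have huge derivatives, but their long brackets are negligible. So they become uniformly smooth in a chart of the type constructed in \cite{NSW85,TW03,St11,SS18}.

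Next we average $d\varphi$ over thin slices transverse to $\cW^u(f^nx)$. Invariance of $\varphi$ along $\cW^u$ makes the result a very smooth covector field along this leaf. Invariance along both foliations makes it almost annihilate $E^s\oplus E^u$. If there is no normal field, it has to be small. We do the same at the other end of the segment and take brackets, as in H\"ormander's theorem \cite{Ho67}. This shows that $\varphi$ is weakly almost constant in the chart.

The errors are small \emph{relative to the mass of $\varphi$}, so this is a Harnack inequality. At a typical point it forces the density of $A$ either to stay bounded below or to decay faster than any power of the radius. Polynomial lower bounds are preserved by H\"older holonomies. This is why the exceptional orbits met by $su$-paths, where no chart is available, never have to be analyzed.

\subsection{Several applications}
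\begin{enumerate}
\item A smooth counterexample to the Pugh--Shub conjecture would have to violate center bunching and also carry normal fields at almost every point.
\item Every smooth path of conservative partially hyperbolic diffeomorphisms can be approximated by a path of stably ergodic ones, stability being understood in the $C^\infty$ topology. The same holds for families of any dimension, and for symplectomorphisms.
\item If almost no leaf carries a normal field, every invariant set agrees mod $0$ with a union of accessibility classes.
\end{enumerate}

\subsection{Organization of the paper}
Section 2 turns the absence of normal fields into an inequality, and constructs the adapted vector fields and charts. Section 3 proves the Harnack inequality and then the three theorems.

\section{Preparations}

\subsection{Constants and standard facts.}\label{ss:const}
Fix a smooth splitting $\tilde E^s\oplus\tilde E^c\oplus\tilde E^u$ close to the invariant one, and a smooth adapted metric making it orthogonal. Scale the metric so that the leafwise unit disks $\cW^s_1(p),\cW^u_1(p)$ are much smaller than the injectivity radius.

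For $*\in\{s,u,cs,cu\}$ take a narrow cone field $\cC^*$, viewed as a set of planes, containing $E^*$ and $\tilde E^*$. There are constants $0<\tau<1$, $\Lambda\ge\max\{2,1/\tau\}$ and smooth functions $a:M\to[\tau^{-1},\Lambda]$, $b:M\to[\Lambda^{-1},\tau]$ such that $\|Df^{\pm1}\|\le\Lambda$ and, for unit vectors $v^*$ in planes of $\cC^*$,
\begin{equation}\label{eq:rates}
|Df\,v^{cs}|\le\tau a,\qquad |Df\,v^u|\ge a/\tau,\qquad |Df\,v^s|\le\tau b,\qquad |Df\,v^{cu}|\ge b/\tau .
\end{equation}
Moreover $Df$ preserves $\cC^u,\cC^{cu}$ and $Df^{-1}$ preserves $\cC^s,\cC^{cs}$. These actions contract by $\tau$ when planes are written as graphs over $\tilde E^*$. The same data work on a $C^1$ neighborhood $\mathcal V$ of $f$.

We use the following standard facts \cite{HPS77,PSW97,BP74,PeS82}, and their analogues for $\cW^s$.
\begin{itemize}
\item The invariant bundles are $\theta$-H\"older, with $\theta\in(0,1]$ depending only on $\tau,\Lambda$. The local holonomies of $\cW^u$ are H\"older.
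\item The leaves are uniformly $C^\infty$ and vary continuously in the $C^\infty$ topology. Along them, the maps $f^{-i}$, $i\ge0$, have uniformly bounded derivatives of each order.
\item The conditional measures of $m$ on unstable plaques have positive densities whose logarithms are uniformly $C^\infty$ along the plaques.
\end{itemize}
For smooth vector fields, $\dv$ is the divergence with respect to $m$. For a field $X$ tangent to a strong foliation and $C^1$ along its leaves, $\dv X$ is the divergence with respect to the conditional measures. Both commute with $f$. If $\varphi$ is bounded and essentially constant on the leaves, and $\psi$ is $C^1$ along them, then
\begin{equation}\label{eq:inv}
\int\varphi\,\dv(\psi X)\,dm=0 .
\end{equation}

Finally, we fix constants depending only on $\tau,\Lambda,\theta$. Take $c_0\in(0,1/2]$ with $\tau^{1-c_0}\Lambda^{c_0}\le1$. Define $\kappa$ by $\Lambda^{2\kappa}=\tau^{-c_0\theta/2}$ and put $\alpha=\kappa/8$, so that $\alpha\le c_0\theta/32$. Then take integers $k\ge2$, $R\ge4$ with
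\begin{equation}\label{eq:k}
2\Lambda\tau^{k\kappa/4}\le1,\qquad k\theta\ge2+\frac{2\log\Lambda}{\log(1/\tau)},\qquad \Lambda\tau^{\alpha(R/2-1)}\le1 .
\end{equation}
In particular $2\Lambda\tau^{k/2}\le1$. The letter $C$ denotes constants independent of the length $n$ of the orbit segment.

\subsection{Leaves without normal fields.}
Let $\xi$ be a covector field along an unstable disk, that is, a section of $T^*M$ over it. Write $\|\xi\|_k$ for its $C^k$ norm, and $S(\xi)$ for the supremum of the norm of $\xi|_{E^s\oplus E^u}$. Since $f^{-1}$ contracts unstable leaves by $\tau^2$, the leafwise covariant derivatives satisfy
\begin{equation}\label{eq:chain}
\nabla^l f_*\xi=\mathcal A_l\,(\nabla^l\xi)\circ f^{-1}+\mathcal B_l\,(\xi,\dots,\nabla^{l-1}\xi)\circ f^{-1},\qquad \|\mathcal A_l\|\le\Lambda\tau^{2l},
\end{equation}
where the linear maps $\mathcal A_l,\mathcal B_l$ are uniformly smooth along the leaves.

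A \emph{history of length $L$} at $q$ is a sequence of $C^k$ covector fields $\xi_{-l}$ along $\cW^u_1(f^{-l}q)$, $0\le l\le L$, each a restriction of the push-forward of the preceding one, with
$$\|\xi_0\|_k=1,\qquad \|\xi_{-l}\|_k\le\tau^{-kl},\qquad S(\xi_{-l})\le1/L .$$
Let $\Sigma^u_L$ be the closure of the set of points having such a history. These sets decrease with $L$; let $\Sigma^u$ be their intersection.

\begin{lemma}\label{le:normal}
If $q\in\Sigma^u$, then $\cW^u(q)$ carries a normal field.
\end{lemma}

\begin{proof}
By \eqref{eq:chain}, every history satisfies $1\le\frac12+C\|\xi_{-1}\|_{k-1}$. By Arzel\`a--Ascoli, longer and longer histories at points tending to $q$ have a nonzero limit $(\xi_{-l})_{l\ge0}$. It satisfies $S(\xi_{-l})=0$, and the $C^{k-1,1}$ norm of $\xi_{-l}$ is at most $C\tau^{-kl}$. The fields $f^l_*\xi_{-l}$ fit together into a field $\xi$ along the whole leaf.

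Suppose that $k'\ge k$ and that the $C^{k'-1,1}$ norm of $\xi_{-l}$ is $O(\tau^{-kl})$. Iterating \eqref{eq:chain}, which holds almost everywhere, expresses $\nabla^{k'}\xi_{-l}$ as a series. Its $i$-th term involves only the derivatives of order less than $k'$ of $\xi_{-l-i}$, and has Lipschitz norm at most $Ci(\Lambda\tau^{2k'})^i\tau^{-k(l+i)}$. The series converges, so the same bound holds with $k'+1$ in place of $k'$. Hence $\xi$ is $C^\infty$.

If $\xi$ had a zero of infinite order, Taylor's formula for $\xi_{-l}$ would give $|\xi|\le C\Lambda^l\tau^{-kl}\tau^{2kl}$ on any given compact part of the leaf, for all large $l$. Then $\xi$ would vanish identically.
\end{proof}

\begin{definition}
A point $p$ is \emph{$(j,L)$-rough} if every $C^k$ covector field $\xi$ along $\cW^u_1(p)$ satisfies
\begin{equation}\label{eq:rough}
|\xi(p)|\le\tau^{kj/2}\|\xi\|_k+L\Lambda^{2j}S(\xi).
\end{equation}
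\end{definition}

\begin{lemma}\label{le:pliss}
There is $\beta>0$ such that $p$ is $(j,L)$-rough whenever
$$L+\#\{1\le i\le j:\ f^ip\in\Sigma^u_L\}<\beta j.$$
\end{lemma}

\begin{proof}
Let $\xi_i$ be the restriction of $f^i_*\xi$ to $\cW^u_1(f^ip)$, and $T_i=\|\xi_i\|_k$. We have $T_{i+1}\le CT_i$ and $T_i\ge\Lambda^{-i}|\xi(p)|$. We may assume $|\xi(p)|>\tau^{kj/2}T_0$, and then $T_j\ge2^j\tau^{kj}T_0$.

The numbers $\log(\tau^{-k}T_i/T_{i-1})$ are thus bounded above and have average at least $\log2$. By the Pliss lemma \cite{Pl72}, there are at least $\beta j$ indices $i\le j$ such that $T_{i-l}\le\tau^{-kl}T_i$ for all $l\le i$, with $\beta$ depending only on the upper bound. For one of them $i>L$ and $f^ip\notin\Sigma^u_L$. So the fields $\xi_{i-l}/T_i$ do not form a history, and $S(\xi_{i-l})>T_i/L$ for some $l\le L$. Since $S(\xi_{i-l})\le\Lambda^jS(\xi)$, we obtain \eqref{eq:rough}.
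\end{proof}

Define $\Sigma^s_L$, $\Sigma^s$ and roughness along $\cW^s$ in the same way, using $f^{-1}$. Put $j_n=\lceil\kappa n\rceil$. We call $x$ \emph{regular} if there is $L$ such that, as $n\to\infty$ and uniformly in $r\le1/L$:
\begin{itemize}
\item the $(j_n,L)$-rough points fill a proportion at least $e^{-o(n)}$ of $\cW^u_r(f^nx)$;
\item the $(j_n,L)$-rough points for $f^{-1}$ fill a proportion at least $e^{-o(n)}$ of $\cW^s_r(x)$.
\end{itemize}

\begin{lemma}\label{le:regular}
Almost every point whose stable and unstable leaves carry no normal field is regular.
\end{lemma}

\begin{proof}
By Lemma \ref{le:normal}, such a point lies in the invariant set $\Omega$ of orbits avoiding $\Sigma^s\cup\Sigma^u$. Let $G_L$ be the set of $p$ such that $\#\{1\le i\le j: f^ip\in\Sigma^u_L\}\le\beta j/2$ for all $j\ge L$. By Birkhoff's theorem, the increasing sets $G_L$ cover $\Omega$ mod $0$. Let $H_L$ be the set of $p$ such that $G_L$ fills at least half of $\cW^u_r(p)$ for every $r\le1/L$. By absolute continuity and the density theorem on the leaves, the sets $H_L$ also cover $\Omega$ mod $0$.

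So for almost every $x\in\Omega$ there is $L$ such that the orbit of $x$ visits $H_L$ with positive frequency. The first visit time $n'\ge n$ then satisfies $n'-n=o(n)$. The set $f^{n-n'}(G_L\cap\cW^u_r(f^{n'}x))$ fills a proportion at least $C^{-1}\Lambda^{-d(n'-n)}$ of $\cW^u_r(f^nx)$. By Lemma \ref{le:pliss}, its points are $(j_n,L)$-rough when $n$ is large. For the second condition it is enough that $x$ belongs to the set $H_L$ defined for $f^{-1}$.
\end{proof}

\subsection{Smooth vector fields adapted to an orbit segment.}
Fix a large $n$ and put
$$\eps=\tau^n,\qquad \eta=\eps^\alpha,\qquad \sigma_i=\prod_{l=i}^{n-1}\frac1{a\circ f^l},\qquad \rho_i=\prod_{l=0}^{i-1}b\circ f^l,\qquad \sigma=\sigma_0,\qquad \rho=\rho_n .$$
Thus $\Lambda^{-n}\le\sigma,\rho\le\eps$. Consider the smooth bundles
$$F^u=\tilde E^u,\qquad F^{cu}=\tilde E^{cu},\qquad F^s=(f^n)^*\tilde E^s,\qquad F^{cs}=(f^n)^*\tilde E^{cs}.$$
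Let $\pi^u,\pi^{cs}$ be the projections of the splitting $F^u\oplus F^{cs}$, and $\pi^{cu},\pi^s$ those of $F^{cu}\oplus F^s$. An object is read \emph{at time $i$} if it is pushed forward by $f^i$.

Let $\iota:M\to\R^N$ be an isometric embedding and $\iota_i=\iota\circ f^i$. For a vector $Y$, the derivative $Y\iota_i\in\R^N$ is $Y$ read at time $i$. Let $V^\nu$ be the gradient of the coordinate $\iota^\nu$, and $V_i^\nu=(f^i)^*V^\nu$. Then $Y=\sum_\nu(Y\iota_i^\nu)V_i^\nu$ for each $i$. Our \emph{generators} are
$$Z^u_\nu=\eta\,\pi^uV_n^\nu,\qquad Z^{cu}_\nu=\rho\,\pi^{cu}V_n^\nu,\qquad Z^s_\nu=\eta\,\pi^sV_0^\nu,\qquad Z^{cs}_\nu=\sigma\,\pi^{cs}V_0^\nu .$$
Every vector field can be written in two ways:
\begin{equation}\label{eq:dec}
Y=\sum_\nu\Big(\frac{Y\iota_n^\nu}{\eta}Z^u_\nu+\frac{Y\iota_0^\nu}{\sigma}Z^{cs}_\nu\Big)
=\sum_\nu\Big(\frac{Y\iota_n^\nu}{\rho}Z^{cu}_\nu+\frac{Y\iota_0^\nu}{\eta}Z^s_\nu\Big).
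\end{equation}
The construction is symmetric under reversing the segment, which exchanges $s$ with $u$ and $\sigma$ with $\rho$.

\begin{definition}
A function $g$, depending on $n$, is \emph{tame} if the following holds for all $J$ and $C_0$, with a constant $C=C(J,C_0)$. Whenever a family of smooth vector fields on a submanifold of $M$ satisfies
\begin{equation}\label{eq:adm}
|Y_1\cdots Y_l\,\iota_i|\le C_0\qquad(0\le i\le n,\ 1\le l\le J),
\end{equation}
it also satisfies $|Y_1\cdots Y_l\,g|\le Cn^l$ for $0\le l\le J$.
\end{definition}

Sums and products of boundedly many tame functions are tame. Let $\cM$ be the module of combinations of generators with tame coefficients.

\begin{lemma}\label{le:tame}
A fixed smooth function of the point and of the planes $F^*$, all read at a time $i\in[0,n]$, is tame. So is a product of $O(n)$ matrices of this kind having norm at most one. Moreover,
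\begin{equation}\label{eq:table}
\frac{Z^u_\nu\iota_i}{\eta\tau^{n-i}\sigma_i},\qquad
\frac{Z^{cs}_\nu\iota_i}{\tau^i\sigma_i},\qquad
\frac{Z^s_\nu\iota_i}{\eta\tau^i\rho_i},\qquad
\frac{Z^{cu}_\nu\iota_i}{\tau^{n-i}\rho_i}\qquad\text{are tame.}
\end{equation}
\end{lemma}

\begin{proof}
Write $Df^iF^u$ as the graph of a matrix $P_i$. Then $P_0=0$ and $P_{i+1}=\Gamma(f^ix,P_i)$, with $\Gamma$ smooth and $\|\partial_P\Gamma\|\le\tau$. Assume \eqref{eq:adm}. By the chain rule and induction on $l$,
$$|Y_1\cdots Y_lP_{i+1}|\le\tau|Y_1\cdots Y_lP_i|+C.$$
So these derivatives are bounded. The other three bundles are treated in the same way. Hence functions of the first kind have bounded derivatives, and Leibniz's rule gives the claim about products.

The second expression in \eqref{eq:table} is the product of the matrices $(\tau a)^{-1}Df\,Q$, read at the times $0,\dots,i-1$, applied to $(\pi^{cs}V_0^\nu)\iota_0$. Here $Q$ is the orthogonal projection to $F^{cs}$. These matrices have norm at most one by \eqref{eq:rates}. The other expressions are similar.
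\end{proof}

In particular $\tau^{i-n}\sigma_i$, $\tau^{-i}\rho_i$, $\Lambda^{i-n}/\sigma_i$ and $\Lambda^{-i}/\rho_i$ are tame. It follows that $Y\iota_i/\eta$ is tame for $Y\in\cM$, and that $Z^{cu}_\nu\iota_i/\eps$ is tame.

\begin{lemma}\label{le:alg}
Let $g$ be tame and $Y_1,\dots,Y_l\in\cM$.
\begin{enumerate}
\item $|Y_1\cdots Y_l\iota_i|\le C\eta^{l/2}$ and $|Y_1\cdots Y_lg|\le C(n\eta^{1/2})^l$. Also $|Z^{cu}_\nu g|\le Cn\eps$.
\item A bracket of $l\ge R$ elements of $\cM$ is a combination of generators whose coefficients are $O(\eta)$, together with their iterated derivatives along $\cM$.
\item For $Y\in\cM$, the function $\dv Y$ and its iterated derivatives along $\cM$ are $O(\eta^{1/3})$. Also $|\dv Z^{cu}_\nu|\le Cn^2\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose the fields $\eta^{-1/2}Y_j$ satisfy \eqref{eq:adm} up to order $J$. Since $\eta^{-1/2}Y_j\iota_i$ is $\eta^{1/2}$ times a tame function and $\eta^{1/2}n^J$ is bounded, they satisfy it up to order $J+1$. This proves the first two bounds by induction. For the third, apply the definition with $J=1$ to $Z^{cu}_\nu/\eps$.

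(2) Apply the first formula in \eqref{eq:dec} to the bracket. By (1), the coefficients and their derivatives are $O(\eta^{R/2}\max\{\eta^{-1},\Lambda^n\})$. This is $O(\eta)$ by \eqref{eq:k}.

(3) It suffices to show that the divergence of a generator $Z$ is a sum of $O(n)$ terms $g\,Z'g'$, with $g,g'$ tame and $Z'$ a generator of the same type. By symmetry assume $Z=\lambda\pi V_n^\nu$, where $(\lambda,\pi)$ is $(\eta,\pi^u)$ or $(\rho,\pi^{cu})$. Put $\pi'=1-\pi$, and let $\nabla^i$ be the pull-back by $f^i$ of the Levi-Civita connection.

As $m$ is invariant, $\dv Z$ differs from
$$\tr(\pi\,\nabla^nZ\,\pi)+\tr(\pi'\,\nabla^nZ\,\pi')$$
by a fixed smooth one-form evaluated on $Z$ at time $n$. The first trace is a tame combination of the components at time $n$ of
$$\nabla^n_{\pi V_n^{\nu'}}Z=(Z'\log\lambda)\,\pi V_n^\nu+\nabla^n_{Z'}\,\pi V_n^\nu,\qquad Z'=\lambda\pi V_n^{\nu'}.$$
It has the required form, since $\log\rho$ is a sum of $n$ tame functions.

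In the second trace write $\nabla^n=\nabla^0+\sum_i(\nabla^{i+1}-\nabla^i)$. Each difference is a fixed smooth tensor at time $i$. The field $Z$ is a section of the fixed bundle $\tilde E^u$ or $\tilde E^{cu}$, so $\pi'\nabla^0Z$ is also tensorial in $Z$, with tame coefficients at time $0$. Hence the second trace is a sum of $O(n)$ terms $g\,Z\iota_i^{\nu'}$.
\end{proof}

\subsection{Charts adapted to a family of vector fields.}
The next lemma is a simple case of the scaling maps of \cite{NSW85,TW03,St11,SS18}. We give the proof because our constants must not depend on the derivatives of the fields in the given metric.

\begin{lemma}\label{le:chart}
Let $Y_1,\dots,Y_q$ be smooth vector fields spanning $TM$, with $[Y_i,Y_j]=\sum_l c_{ij}^lY_l$. For each $x\in M$ there are a ball $B\subset\R^d$ centered at $0$ and a local diffeomorphism $\Phi:B\to M$, of the form $\Phi(y)=\exp(\sum_{l\le d}y_lY_{i_l})x$, such that:
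\begin{enumerate}
\item the fields $\Phi^*Y_i$ have bounded derivatives of all orders;
\item the coordinate fields are combinations of the $\Phi^*Y_i$, with coefficients having bounded derivatives of all orders;
\item the logarithm of the density of $\Phi^*m$ has bounded derivatives of all positive orders.
\end{enumerate}
The radius of $B$ and all bounds depend only on $d$, $q$ and on bounds for $c_{ij}^l$, $\dv Y_i$ and their iterated derivatives along the $Y_i$.
\end{lemma}

\begin{proof}
Reorder the fields so that $\Delta=|m(Y_1,\dots,Y_d)|$ is maximal at $x$ among all $d$-tuples. Where $\Delta\neq0$, write $Y_j=\sum_{i\le d}p_{ji}Y_i$. By Cramer's rule $|p_{ji}(x)|\le1$. Taking brackets with $Y_l$ shows that $Y_lp$ is a quadratic polynomial in $p$, with the $c$'s as coefficients. Likewise $Y_l\log\Delta-\dv Y_l$ is affine in $p$, with the $c$'s as coefficients.

So along the rays of $\Phi$, up to a uniform radius, $|p_{ji}|\le2$ and $\Delta\ne0$. There, $p$ and the structure functions $\tilde c$ of the frame $Y_1,\dots,Y_d$ are bounded with all their derivatives along the $Y_i$.

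Write $\partial_j\Phi=\sum_{i\le d}U_{ji}(y)Y_i$. The matrix $\mathcal U(s)=sU(sy)$ solves the variational equation
$$\mathcal U_{ji}'=\delta_{ji}-\sum_{l,l'}y_l\,\mathcal U_{jl'}\,\tilde c_{ll'}^{\,i}(\Phi(sy)),\qquad \mathcal U(0)=0 .$$
Hence $\|U-I\|\le1/2$ on a ball of uniform radius. If $U$ is bounded in $C^J$, then $\tilde c\circ\Phi$ is bounded in $C^{J+1}$, and so is $U$ by the equation. By induction, $U$, $p\circ\Phi$ and the derivatives of $\log\Delta\circ\Phi$ are bounded in every $C^J$ norm. The density of $\Phi^*m$ is $|\det U|\,\Delta\circ\Phi$, so the three claims follow.
\end{proof}

Let $\{Z_I\}$ be the list of iterated brackets of at most $R$ generators. By the Jacobi identity and Lemma \ref{le:alg}, Lemma \ref{le:chart} applies to this list with bounds independent of $n$. We obtain charts $\Phi_{n,x}:B\to M$, and we shrink $B$ slightly so that the bounds hold near its closure.

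We pull all objects back to $B$ without changing notation, and call them \emph{uniformly smooth} if their derivatives of each order are bounded independently of $n$ and $x$. Tame functions, elements of $\cM$ and $\rho/\rho(x)$ are uniformly smooth. The map $\Phi_{n,x}$ need not be injective. Still, by a partition of unity, \eqref{eq:inv} holds on $B$ for compactly supported $\psi$.

\section{Proofs}

Let $A$ be bi-essentially saturated and $\varphi=1_A$. In Sections \ref{ss:slices}--\ref{ss:harnack} we fix a regular point $x$ and a large $n$, and work in the chart $\Phi_{n,x}$. Integrals are taken with respect to $\Phi_{n,x}^*m$, normalized to have mass one, unless another measure is indicated. Put
$$\sM=\sM_n=\int_B\varphi .$$
The balls $B\supset B_1\supset B_2\supset B_3$ below are concentric, with radii independent of $n$ and $x$.

\subsection{Averages of $\varphi$ over thin slices are smooth.}\label{ss:slices}
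Let $d_u=\dim E^u$. Take exponential coordinates at $f^nx$, and let $t\in\R^{d_u}$ be their component along $\tilde E^u$. Put $T=t\circ f^n/\eta$. For $v\in\R^{d_u}$, define $X_v\in E^u$ and $\hat X_v\in F^u$ by
$$X_vT=\hat X_vT=v .$$
Then $\hat X_v$ is a tame combination of the $Z^u_\nu$. Also $YT$ is tame for $Y\in\cM$. So $T$ is a uniformly smooth submersion on $B$, with uniformly surjective derivative.

Let $|v|\le1$. The fields $X_v/\eta$ satisfy \eqref{eq:adm} along every unstable leaf. The product argument of Lemma \ref{le:tame}, with $E^u$ in place of $F^u$, shows that $X_v\iota_0/(\eta\eps\sigma)$ obeys the tame bounds along these leaves. By the first formula in \eqref{eq:dec}, $X_v$ is therefore a combination of generators whose coefficients are bounded, with all their iterated derivatives along the fields $X_v$. Consequently
$$|X_{v_1}\cdots X_{v_l}\psi|\le C\|\psi\|_{C^l}\qquad\text{for smooth $\psi$ on $B$.}$$
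The function $\dv X_v$ and its derivatives along these fields are $O(\eta)$.

At time $n$ the angle between $E^u$ and $F^u$ is $O(\eps)$. So $X_v-\hat X_v$ has size $O(\eta\eps)$ at time $n$ and $O(\eta\eps\sigma)$ at time $0$. By \eqref{eq:dec},
\begin{equation}\label{eq:close}
|X_v-\hat X_v|\le C\eps\quad\text{in the chart.}
\end{equation}

Let $\chi$ be a smooth probability density supported in the unit ball of $\R^{d_u}$. Put
$$h=\eps^{1/2}/\eta\le\eta,\qquad \chi_s=h^{-d_u}\chi\Big(\frac{T-s}h\Big),\qquad I_s(\psi)=\int\varphi\,\psi\,\chi_s ,$$
for $s\in\R^{d_u}$ and compactly supported $\psi$. Then $\int I_s(\psi)\,ds=\int\varphi\psi$. Since $X_v\chi_s=-\partial_v\chi_s$, where $\partial_v$ acts on $s$, formula \eqref{eq:inv} gives
\begin{equation}\label{eq:der}
\partial_vI_s(\psi)=I_s(X_v\psi+\psi\dv X_v).
\end{equation}
Iterating, the derivatives of order $l$ of $s\mapsto I_s(\psi)$ have $L^1$ norm at most $C\|\psi\|_{C^l}\sM$. A compactly supported function is bounded by the $L^1$ norm of its mixed derivative $\partial_1\cdots\partial_{d_u}$. Taking for $\psi$ a cutoff equal to one on a smaller ball $B_1$, we get
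\begin{equation}\label{eq:mass}
\int_{B_1}\varphi\,\chi_s\le C\sM\quad\text{for every }s.
\end{equation}
The same holds for any fixed smooth kernel in place of $\chi$. We use it also for a kernel $\tilde\chi\ge\chi+|\nabla\chi|$ supported in the ball of radius $2$. Together with \eqref{eq:der}, it gives
\begin{equation}\label{eq:smooth}
|\partial_s^lI_s(\psi)|\le C\|\psi\|_{C^l}\sM\qquad\text{for $\psi$ supported in $B_1$.}
\end{equation}

\subsection{The slices have small diameter at time $n$.}
Let $\gamma(s)$ be the point of the local unstable leaf of $f^nx$ with $t=\eta s$.

\begin{lemma}\label{le:thin}
There is a ball $B_2\subset B_1$ such that, if $y\in B_2$ and $|T(y)-s|\le2h$, then the distance from $f^n\Phi_{n,x}(y)$ to $\gamma(s)$ is at most $C\eps^{c_0}$.
\end{lemma}

\begin{proof}
Put $i=n-\lfloor c_0n\rfloor$, so that $\tau^i\Lambda^{n-i}\le1$. Then $\rho_i/\sigma_i$ is tame, and \eqref{eq:table} shows that $Z\iota_i/\sigma_i$ is tame for every generator $Z$. The derivatives of $\log\sigma_i$ along $\cM$ are bounded, so $|Z_I\iota_i|\le C\sigma_i$ for all $I$.

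A unit vector $Y$ of the chart thus has length $O(\sigma_i)$ at time $i$. By \eqref{eq:rates}, $\pi^{cs}Y$ has length $O(\tau^{n-i})=O(\eps^{c_0})$ at time $n$. If $YT=0$, the same holds for $Y$, because $\ker dt$ is uniformly transverse to $\cC^u$.

The fields $X_v$ are bounded in the chart, so $f^{-n}\gamma(s)$ lifts to a point at distance $O(|s|)$ from the origin when $s$ is small. If $B_2$ is small, $y$ is joined to the lift of $f^{-n}\gamma(T(y))$ by a path of bounded length in a fiber of $T$. At time $n$ this path has length $O(\eps^{c_0})$. Finally $\gamma(T(y))$ and $\gamma(s)$ are $O(\eps^{1/2})$ apart.
\end{proof}

\subsection{The derivative of $\varphi$ along $Z^{cu}$ is small on rough slices.}
Let $w$ be smooth and supported in $B_2$. Identify $e\in T_{\gamma(s)}M$ with a constant vector field in our coordinates at time $n$. Define a covector field along $\cW^u(f^nx)$ by
$$\xi(s)(e)=\int\varphi\,\dv(w\chi_se),$$
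extended by zero to the rest of the leaf.

\begin{lemma}\label{le:xi}
We have
$$\|\xi\|_k\le C\Lambda^n\eta^{-k-1}\|w\|_{C^{k+1}}\sM,\qquad S(\xi)\le C\frac{\eps^{c_0\theta}}{\rho(x)}\|w\|_{C^1}\sM .$$
\end{lemma}

\begin{proof}
Let $e$ be a unit constant field. By the second formula in \eqref{eq:dec}, $\eta\Lambda^{-n}e$ is uniformly smooth in the chart. Also
$$\xi(s)(e)=I_s(\dv(we))-\partial_vI_s(w),\qquad v=eT=O(1/\eta).$$
Each derivative along the leaf costs $1/\eta$ times a derivative in $s$. So \eqref{eq:smooth} gives the first bound.

Now let $e\in E^s\oplus E^u$ at $\gamma(s)$, and put $\psi=w\chi_s$. Split the constant field as $e=X+Y$, with $X\in E^s$ and $Y\in F^{cu}$. The field $X$ is smooth along stable leaves, so \eqref{eq:inv} gives
\begin{equation}\label{eq:fried}
\xi(s)(e)=\int\varphi\,\big(Y\psi+\psi\dv e-\psi\dv X\big).
\end{equation}

By Lemma \ref{le:thin} and H\"older continuity, on the support of $\psi$ the vector $e$ is within $C\eps^{c_0\theta}$ of $E^s\oplus E^u$, and hence of $E^s\oplus F^u$, at time $n$. So $Y=Y'+Y''$, where at time $n$ the part $Y'\in F^u$ is bounded and $Y''\in F^{cu}$ is $O(\eps^{c_0\theta})$. In the chart, $|Y'|\le C/\eta$ and $|Y''|\le C\eps^{c_0\theta}/\rho$. Also $|Y\chi_s|\le C\eps^{-1/2}\tilde\chi_s$. Since $\rho\le\eps$, we get
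$$|Y\psi|\le C\eps^{c_0\theta}\rho^{-1}\|w\|_{C^1}\tilde\chi_s .$$

It remains to bound $\dv X$. We compute at time $n$. Write $Y=\sum_\nu Y^\nu W^\nu$, where $W^\nu=\pi^{cu}V_n^\nu=Z^{cu}_\nu/\rho$ and the $Y^\nu$ are bounded. Let $\Pi$ be the projection to $E^s$ along $F^{cu}$. The stable leaves and the conditional densities are uniformly smooth, so $\dv X=\tr(\Pi\nabla X|_{E^s})+O(1)$. Since $\Pi W^\nu=0$, the derivatives of the $Y^\nu$ drop out of this trace:
\begin{align*}
\dv X&=O(1)-\sum_\nu Y^\nu\tr\big(\Pi\nabla W^\nu|_{E^s}\big)\\
&=O(1)-\sum_\nu Y^\nu\Big[\dv W^\nu-\tr\big((1-\Pi)\nabla W^\nu|_{F^{cu}}\big)\Big].
\end{align*}
The last trace involves only derivatives of tame functions along $F^{cu}$. By Lemma \ref{le:alg}, the expression in brackets is $O(n^2\eps/\rho)$. Inserting these bounds in \eqref{eq:fried} and using \eqref{eq:mass} proves the second estimate.
\end{proof}

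Suppose that $\gamma(s)$ is $(j_n,L)$-rough. By the choice of the constants,
$$\tau^{kj_n/2}\Lambda^n\eta^{-k-1}\le(\Lambda\tau^{k\kappa/4})^n\le1,\qquad \Lambda^{2j_n}\le C\eps^{-c_0\theta/2}.$$
Hence \eqref{eq:rough} and Lemma \ref{le:xi} give
$$|\xi(s)|\le C\eps^{c_0\theta/2}\rho(x)^{-1}\|w\|_{C^{k+1}}\sM,$$
where from now on $C$ may depend on $L$.

Let $Z=Z^{cu}_\nu$. Then $Z/\rho(x)$ is a combination of the constant fields at time $n$ with uniformly smooth coefficients, which we can absorb into $w$. Also $|Z\chi_s|\le C\eps^{1/2}\tilde\chi_s$ and $\dv Z=O(n^2\eps)$. Therefore
\begin{equation}\label{eq:good}
|I_s(Zw)|\le C\eta\|w\|_{C^{k+1}}\sM\qquad\text{if $\gamma(s)$ is $(j_n,L)$-rough.}
\end{equation}

\subsection{The estimate extends to all slices.}
The rough points need not be dense, so we use the fact that long brackets are negligible. Fix a small $r_3>0$ and a smaller ball $B_3$ on which $|T|\le r_3/2$. Let $w$ be supported in $B_3$, with $\|w\|_{C^{k+1}}\le1$, and let $|s_0|\le r_3$.

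Since $x$ is regular, the parameters $|s|\le r_3$ satisfying \eqref{eq:good} form a set of measure at least $e^{-o(n)}$. By polar coordinates there is a unit vector $v$ such that $s_0+rv$ is in this set for a set of $r\in[0,2r_3]$ of measure at least $e^{-o(n)}$.

Let $\tilde w$ agree with $w$ on the hypersurface $v\cdot(T-s_0)=0$ and be constant along $\hat X_v$. Cut it off smoothly in the region $3r_3\le|v\cdot(T-s_0)|\le4r_3$. If $r_3$ and $B_3$ are small, $\tilde w$ is supported in $B_2$, and $\|\tilde w\|_{C^{k+1}}\le C$. Put
$$Z_0=Z,\qquad Z_{l+1}=[\hat X_v,Z_l],\qquad g_l(r)=I_{s_0+rv}(Z_l\tilde w),\qquad 0\le r\le2r_3 .$$
On these slices $\hat X_vZ_l\tilde w=Z_{l+1}\tilde w$. By \eqref{eq:close}, \eqref{eq:der}, \eqref{eq:mass} and Lemma \ref{le:alg}(2),
$$g_l'=g_{l+1}+O(\eta\sM)\quad(l<R),\qquad g_R=O(\eta\sM).$$
So $g_0$ is within $C\eta\sM$ of a polynomial of degree less than $R$.

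The Remez inequality bounds such a polynomial on $[0,2r_3]$ by $(C/|E|)^R$ times its supremum on any measurable subset $E$. With \eqref{eq:good} we obtain $|g_0(0)|\le e^{o(n)}\eta\sM$.

The function $\tilde w-w$ vanishes on the hypersurface, and $|ZT|\le C\rho/\eta\le Ch$. So $Z(\tilde w-w)=O(h)$ on the slice at $s_0$. Thus $|I_{s_0}(Zw)|\le C\eta^{1/3}\sM$ for large $n$. Integrating in $s_0$,
\begin{equation}\label{eq:weak}
\Big|\int\varphi\,Zw\Big|\le C\eta^{1/3}\|w\|_{C^{k+1}}\sM\qquad\text{for $w$ supported in $B_3$.}
\end{equation}

\subsection{$\varphi$ is almost constant in the chart.}
We have proved \eqref{eq:weak} for $Z=Z^{cu}_\nu$. By \eqref{eq:inv}, \eqref{eq:close} and Lemma \ref{le:alg}(3),
$$\int\varphi\,\dv(w\hat X_v)=\int\varphi\,\big((\hat X_v-X_v)w+w(\dv\hat X_v-\dv X_v)\big)=O\big(\eta^{1/3}\|w\|_{C^1}\sM\big).$$
Each $Z^u_\nu$ is a uniformly smooth combination of the $\hat X_v$, so \eqref{eq:weak} holds for $Z^u_\nu$ too. Reversing the orbit segment and using the second condition in the definition of a regular point, we get it for $Z^{cs}_\nu$ and $Z^s_\nu$, after shrinking $B_3$.

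Since $[Z,Z']w=Z(Z'w)-Z'(Zw)$, estimate \eqref{eq:weak} holds for every $Z_I$ with the $C^J$ norm, $J=k+R$. The divergences of the $Z_I$ are $O(\eta^{1/3})$. By Lemma \ref{le:chart}(2), every smooth field $W$ supported in $B_3$ therefore satisfies
$$\Big|\int\varphi\,\dv W\Big|\le C\eta^{1/3}\|W\|_{C^J}\sM .$$

Fix a small closed cube $Q$ centered at $0$, in the interior of $B_3$. A smooth function supported in $Q$ with zero integral is the Euclidean divergence of a field supported in $B_3$, with control of the $C^J$ norm. Using Lemma \ref{le:chart}(3) to pass between the two divergences, we conclude that
\begin{equation}\label{eq:const}
\Big|\int\varphi\,\psi_1\,dy-\int\varphi\,\psi_2\,dy\Big|\le C\eta^{1/3}\|\psi_1-\psi_2\|_{C^J}\,\sM
\end{equation}
for any two smooth probability densities $\psi_1,\psi_2$ supported in $Q$.

\subsection{The Harnack inequality.}\label{ss:harnack}
Fix a smooth probability density $\phi$, supported in a small ball in the space of vectors $\lambda=(\lambda_I)$, and define
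$$\sA_n(x)=\int\phi(\lambda)\,\varphi\Big(\exp\Big(\sum_I\lambda_IZ_I\Big)x\Big)\,d\lambda .$$
If the ball is small enough, $\lambda\mapsto\exp(\sum\lambda_IZ_I)x$ is, in the chart, a uniformly smooth submersion into $Q$ with uniformly surjective derivative. So $\sA_n(x)$ is the integral of $\varphi$ against a uniformly smooth probability density supported in $Q$. For the same reason $\sA_n$ is a continuous function on $M$.

The maps $\exp(\sum\lambda_IZ_I)$ have bounded Jacobians and tend uniformly to the identity. Approximating $\varphi$ by continuous functions, we get
\begin{equation}\label{eq:L1}
\sA_n\to\varphi\quad\text{in }L^1(m).
\end{equation}

\begin{lemma}\label{le:harnack}
There is an integer $q$ such that, for every regular $x$ and all large $n$,
$$|\sA_{n+q}(x)-\sA_n(x)|\le C\tau^{\alpha n/3}\sM_n,\qquad \sM_{n+q}\le C\big(\sA_n(x)+\tau^{\alpha n/3}\sM_n\big).$$
\end{lemma}

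\begin{proof}
For fixed $q$, the notion of tameness is the same for the lengths $n$ and $n+q$. By \eqref{eq:dec}, a field $Y$ belongs to $\cM$ as soon as one of the pairs
$$(Y\iota_0/\sigma,\ Y\iota_n/\eta),\qquad (Y\iota_0/\eta,\ Y\iota_n/\rho)$$
is tame. By \eqref{eq:table}, each generator satisfies one of these two conditions, and the conditions do not change when $n$ is replaced by $n+q$. So the two lengths define the same module $\cM$. Hence the brackets $Z'_I$ for length $n+q$ are uniformly smooth and uniformly spanning in the chart $\Phi_{n,x}$, with constants depending on $q$.

Moreover, \eqref{eq:table} shows that for a generator of length $n+q$ the relevant pair is bounded by $C\tau^{\alpha q}$, with $C$ independent of $q$. The derivatives of tame functions along $\cM$ tend to zero as $n\to\infty$. So $|Z'_I|\le C\tau^{\alpha q}+o(1)$ in the chart.

Fix $q$ so large that $\Phi_{n+q,x}$, and the map defining $\sA_{n+q}(x)$, lift through $\Phi_{n,x}$ to maps with values in $\frac12Q$. Then $\sA_{n+q}(x)$ is also the integral of $\varphi$ against a uniformly smooth probability density supported in $Q$. The first inequality follows from \eqref{eq:const}.

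The lift of $\Phi_{n+q,x}$ is uniformly smooth, with uniformly invertible derivative. It therefore has bounded multiplicity, and $\sM_{n+q}\le C\int_{Q/2}\varphi\,dy$. Apply \eqref{eq:const} with a fixed density $\psi_1$ that is positive on $\frac12Q$ to obtain the second inequality.
\end{proof}

\subsection{Proof of Theorem \ref{th:sat}}
The set $\hat A$ is Borel and contains the Lebesgue density points of $A$. Let $y$ be in the local stable or unstable leaf of $x$. The plaques meeting $B(x,r)$ pass within distance $Cr^{\theta'}$ of $y$, where $\theta'\in(0,1]$ is a H\"older exponent of the holonomies. The set $A$ is a union of plaques mod $0$, and the conditional densities are bounded below. Hence
$$m\big(A\cap B(y,2Cr^{\theta'})\big)\ge C^{-1}r^d\,m\big(A\cap B(x,r)\big).$$
So $\hat A$ is bi-saturated.

By Lemma \ref{le:regular}, it remains to show that almost every regular $x\notin A$ lies outside $\hat A$. Let $n$ run through the multiples of $q$. Since $\sM_n\le1$, Lemma \ref{le:harnack} shows that $\sA_n(x)$ converges. By \eqref{eq:L1}, the limit is $0$ for almost every regular $x\notin A$.

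For such $x$, put $\sM_n^*=\sup_{i\ge n}\sM_i$. Summing the first inequality of Lemma \ref{le:harnack} gives $\sA_n(x)\le C\tau^{\alpha n/3}\sM_n^*$. The second inequality then gives
$$\sM^*_{n+q}\le C\tau^{\alpha n/3}\sM^*_n .$$
So $\sM_n$ decays faster than any exponential.

By \eqref{eq:dec}, a unit vector of $M$ has length at most $C\Lambda^n/\eta$ in the chart. Lifting geodesics, we see that $\Phi_{n,x}(B)$ contains the ball of radius $r_n=C^{-1}\eta\Lambda^{-n}$ about $x$. The total mass of $\Phi_{n,x}^*m$ is bounded, so $m(A\cap B(x,r_n))\le C\sM_n$. This is smaller than any given power of $r_n$ when $n$ is large. Thus $x\notin\hat A$. \qed

\subsection{Proof of Theorem \ref{th:main}}
Suppose that (2) fails, and let $A$ be bi-essentially saturated with $0<m(A)<1$. The sets $\hat A$ and $\widehat{M\setminus A}$ are bi-saturated and have positive measure. By essential accessibility they have full measure. By Theorem \ref{th:sat}, almost every point whose leaves carry no normal field belongs to both $A$ and $M\setminus A$. This is absurd, so every bi-essentially saturated set is trivial.

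Every set in the Pinsker algebra of a volume preserving partially hyperbolic $C^2$ diffeomorphism is bi-essentially saturated (\cite{BP74}; see \cite[Section 5]{BW10}). So the Pinsker algebra is trivial. This is the Kolmogorov property, and it implies ergodicity. \qed

\subsection{Proof of Theorem \ref{th:fam}}
Suppose first that $\Sigma^s=\Sigma^u=\emptyset$. By compactness, $\Sigma^s_L=\Sigma^u_L=\emptyset$ for some $L$. By Lemma \ref{le:pliss}, every point is $(j,L)$-rough for all large $j$, for both $f$ and $f^{-1}$. Letting $j\to\infty$ in \eqref{eq:rough} shows that there are no normal fields.

In this case Lemma \ref{le:harnack} holds uniformly in $x$, so the continuous functions $\sA_{nq}$ converge uniformly. By \eqref{eq:L1}, $1_A$ agrees almost everywhere with a continuous function. Since $M$ is connected, $A$ is trivial, and $f$ has the Kolmogorov property. It therefore suffices to make $\Sigma^s$ and $\Sigma^u$ empty in a robust way.

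Let $\mathbb D$ be the closed unit ball of $\R^{d_u}$. For $K>1$, let $\mathcal G_K$ be the set of pairs $(\gamma,\xi)$ such that $\gamma:\mathbb D\to M$ is an immersion tangent to $\cC^u$, $\xi$ is a covector field along $\gamma$, and
$$\|\gamma\|_{C^k}\le K,\qquad \|\xi\|_{C^k}\le K,\qquad |D\gamma\,v|\ge|v|/K,\qquad |\xi(0)|=1 .$$
If $\Sigma^u\neq\emptyset$, the field $\xi_{-1}$ in the proof of Lemma \ref{le:normal} has bounded $C^k$ norm and $C^{k-1}$ norm bounded below. By interpolation its $C^0$ norm is bounded below. Restricting it to a smaller disk and normalizing, we get a pair in $\mathcal G_K$ that annihilates $E^s$. Here $K$ is uniform on a $C^\infty$ neighborhood of any compact subset of $\mathcal V$. So for maps $g$ in such a neighborhood, $\Sigma^u$ is empty whenever
\begin{equation}\label{eq:open}
\inf_{(\gamma,\xi)\in\mathcal G_K}\ \sup_{t\in\mathbb D}\ \big|\xi(t)|_{E^s(\gamma(t),g)}\big|>0 .
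\end{equation}
Condition \eqref{eq:open} is open in $g$, because $E^s$ depends continuously on the map.

Cover the parameter space by finitely many compact pieces, each contained in one neighborhood $\mathcal V$ as in Section \ref{ss:const}. Apply the next lemma successively to each piece, and then to the inverse maps, taking each perturbation small enough to preserve the conditions already obtained. This proves the theorem.

\begin{lemma}
Let $(f_z)$ be a compact smooth family in $\mathcal V$, and let $K>1$, $r\ge2$. There is a volume preserving $C^\infty$ diffeomorphism $h$, arbitrarily $C^r$ close to the identity, such that every $f_z\circ h$ satisfies \eqref{eq:open}. In the symplectic case $h$ can be taken symplectic.
\end{lemma}

\begin{proof}
\emph{The perturbations.} Let $\delta$ be small. Cover $M$ by $O(\delta^{-d})$ balls $U$ of radius $\delta$ in volume preserving charts, so that the balls $3U$ have bounded overlap. For $H\in\mathfrak{sl}_d$ and $v\in\R^d$ with $|H|\le\delta^r$, $|v|\le\delta^{r+1}$, let $h_U$ be a volume preserving map supported in $3U$ and equal to $y\mapsto e^Hy+v$ on $2U$. It is obtained by composing the time-one maps of divergence free cutoffs of the fields $Hy$ and $v$, and it is $O(\delta)$ close to the identity in $C^r$. In the symplectic case use Darboux charts, $H\in\mathfrak{sp}_d$ and Hamiltonian cutoffs.

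Choose the parameters $\omega=(H_U,v_U)_U$ independently and uniformly, and let $h_\omega$ be the composition of the $h_U$ in a fixed order. It is $O(\delta)$ close to the identity in $C^r$.

Put $\ell=\delta^{d+r}$. Let $j$ be minimal with $\tau^j\le\ell$, and let $j'=(k+1)j$. Fix $z$ and $(\gamma,\xi)\in\mathcal G_K$, and write $g=f_z\circ h_\omega$. Given $C_1$, call $\omega$ \emph{bad} if
$$\big|\xi(t)|_{E^s(\gamma(t),g)}\big|\le C_1\ell^{k\theta}\quad\text{for all }|t|\le\ell .$$
We claim that for every integer $P$ and all small $\delta$, the probability of being bad is at most $2(C\ell)^P$.

\emph{Separated test points.} Choose $t_1,\dots,t_P$ independently and uniformly in $\ell\mathbb D$, and put $p_i=\gamma(t_i)$. Call them \emph{separated} if
$$d(g^lp_{i'},g^jp_i)>C_2\delta\qquad\text{for all }(i',l)\ne(i,j),\ 0\le l\le j' .$$
Here $C_2\delta$ is much larger than the diameters of the balls $3U$. We show that, for each $\omega$, the points are separated with probability at least $1/2$.

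Distances along the iterates of $\gamma$ expand by $\tau^{-2}$, and angles between tangent planes contract by $\tau$ up to an error proportional to the distance. Summing the geometric series shows that these iterates have bounded curvature, and that $g^{-l}$ has bounded distortion on their intrinsic balls of a fixed small radius $r_0$. For $l\ge j$, such balls centered in $g^l\gamma(\ell\mathbb D)$ lie in $g^l\gamma(2\ell\mathbb D)$.

Consider a subset of $g^l\gamma(\ell\mathbb D)$ that meets each such ball in a set of diameter $O(\delta)$. Taking a maximal $r_0$-separated subset of it and comparing with the disjoint balls of radius $r_0/2$, we see that it contains $g^lp_i$ with probability $O(\delta)$. For $i'\neq i$, apply this at time $j$ to the ball of radius $C_2\delta$ about $g^lp_{i'}$. For $i'=i$, apply it at time $\max\{l,j\}$ to the set $\{y:d(y,g^{-|l-j|}y)\le C_2\delta\}$. This set qualifies because $g^{-|l-j|}$ contracts the disk by $\tau^2$, and intrinsic and ambient distances almost agree on the small balls. Separation thus fails with probability $O(P^2j'\delta)\le1/2$.

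\emph{Independence.} Now fix the $t_i$. We bound the probability that $\omega$ is bad and the points are separated. Specify balls $U_i\ni g^jp_i$, which can be done in $O(\delta^{-dP})$ ways, and freeze the parameters of all the other balls.

By separation, $3U_i$ is visited up to time $j'$ only by $g^jp_i$. So the point $y_i$ at which $h_{U_i}$ is applied is determined by the frozen parameters. So is the derivative $N_i$ of the map taking $p_i$ to $y_i$, and $\|N_i^{\pm1}\|\le C\Lambda^j$. Use $H_i$ and $y_i'=e^{H_i}y_i+v_i$ as the parameters of $U_i$. Their law is bounded by a constant times the product of the uniform laws on balls of radii $\delta^r$ and $C\delta^{r+1}$.

Freeze the $y_i'$ as well. This determines the remaining orbits and their derivatives up to time $j'$. Hence the plane $e^{H_i}N_iE^s(p_i,g)$ is within $C\tau^{j'-j}\le C\ell^k$ of a plane that does not depend on $H_1,\dots,H_P$. Let $e_i$ be a unit vector in that plane, and let $\zeta_i$ be the covector $\xi(t_i)N_i^{-1}$, normalized. If $\omega$ is bad, then
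$$|\zeta_i(e^{-H_i}e_i)|\le C\ell^{k\theta}\Lambda^{2j}\qquad(1\le i\le P).$$
The groups $SL_d$ and $Sp_d$ act transitively on nonzero vectors. So $H\mapsto\zeta_i(e^{-H}e_i)$ has gradient bounded below at $0$, and each of these $P$ independent events has probability at most $C\delta^{-r}\ell^{k\theta}\Lambda^{2j}$.

By \eqref{eq:k}, $\ell^{k\theta}\Lambda^{2j}\le C\ell^2$. The total probability is therefore at most $(C\delta^{-d-r}\ell^2)^P=(C\ell)^P$. Fubini's theorem in $(\omega,t_1,\dots,t_P)$ proves the claim.

\emph{Conclusion.} Sort the triples $(z,\gamma,\xi)$ according to $z$ and to the $(k-1)$-jets of $\gamma$ and $\xi$ at $0$, up to precision $\ell^k$. There are at most $\ell^{-C_3}$ classes, with $C_3$ independent of $P$. Choose one triple in each class, and take $P>C_3+1$. For small $\delta$, some $\omega$ is not bad for any of the chosen triples.

Two triples in the same class differ by $O(\ell^k)$ on $\ell\mathbb D$. The bundle $E^s$ is $\theta$-H\"older in the point and in $z$, uniformly in $\omega$; this is the usual estimate, applied to $(z,x)\mapsto(z,f_zh_\omega x)$. So if $C_1$ was chosen large enough, the infimum in \eqref{eq:open} is at least $\ell^{k\theta}$ for every $f_z\circ h_\omega$.
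\end{proof}

\end{document}
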